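\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\abs}[1]{\lvert #1 \rvert}
\newcommand{\norm}[1]{\lVert #1 \rVert}
\newcommand{\angles}[1]{\langle #1 \rangle}
\newcommand{\cH}{\mathcal H}
\newcommand{\cW}{\mathcal W}
\newcommand{\cR}{\mathcal R}
\newcommand{\cL}{\mathcal L}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cC}{\mathcal C}
\newcommand{\cV}{\mathcal V}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Subcritical non-uniqueness for Y-M]{Non-uniqueness for the Yang-Mills system at subcritical regularity}
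\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Finite-energy solutions of the Maxwell-Klein-Gordon system on $\R^{1+3}$ are unconditionally unique. The proofs use the null structure and the fact that the regularity lies above the scaling threshold. We show that for a non-abelian gauge field these two properties do not imply uniqueness. The scale invariant spaces for the Yang-Mills potential are $\dot H^{1/2}$ and $L^3$. For every $p<\infty$ we find $s>1/2$ and solutions in Coulomb gauge which are continuous in time with values in $H^s\cap L^p$, have nonzero curvature, and are compactly supported in space-time. More generally, every smooth solution can be altered inside an arbitrarily small open set, by an amount arbitrarily small in these norms, to give a solution that is not gauge equivalent to it. The range of $p$ is optimal: we prove weak-strong uniqueness at $p=\infty$.
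\end{abstract}

\maketitle

\section{Introduction}\label{A}

We use coordinates $(x^0,x^1,x^2,x^3)=(t,x)$ on Minkowski space $\R^{1+3}$, with the metric $\diag(-1,1,1,1)$ and the summation convention. Greek indices take the values $0,\dots,3$ and roman indices the values $1,2,3$. The spatial gradient is $\nabla$, the space-time gradient is $\partial$, and $\square=-\partial_t^2+\Delta$.

The Yang-Mills system (Y-M) is the version of Maxwell's equations in which the field carries its own charge. Fix a nontrivial compact semisimple group $G$ of unitary matrices, for instance $SU(2)$, and an invariant inner product on its Lie algebra $\mathfrak g$. A potential is a $\mathfrak g$-valued 1-form $A=(A_0,\mathbf A)$, and its curvature is
$$
  F_{\mu\nu}(A)=\partial_\mu A_\nu-\partial_\nu A_\mu+[A_\mu,A_\nu].
$$
The system reads
\begin{equation}\label{A:2}
  \cR_\nu(A)\equiv\partial^\mu F_{\mu\nu}+[A^\mu,F_{\mu\nu}]=0.
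\end{equation}
For an arbitrary potential we call $\cR(A)$ its \emph{defect}. Sorting the terms by degree gives $\cR(A)=\cL A+\cQ(A,A)+\cC(A)$, where
\begin{equation}\label{A:4}
\left\{
\begin{aligned}
  \cL A_\nu&=\square A_\nu-\partial_\nu\partial^\mu A_\mu,\\
  \cQ_\nu(A,B)&=\partial^\mu[A_\mu,B_\nu]+[A^\mu,\partial_\mu B_\nu]-[A^\mu,\partial_\nu B_\mu],\\
  \cC_\nu(A)&=[A^\mu,[A_\mu,A_\nu]].
\end{aligned}
\right.
\end{equation}

A function $U\colon\R^{1+3}\to G$ acts on solutions by the \emph{gauge transformation}
\begin{equation}\label{A:6}
  A_\mu\longrightarrow UA_\mu U^{-1}-(\partial_\mu U)U^{-1},
  \qquad F_{\mu\nu}\longrightarrow UF_{\mu\nu}U^{-1}.
\end{equation}
Uniqueness can therefore only be expected modulo \eqref{A:6}, or after a gauge condition has been imposed. We shall use the \emph{Coulomb condition} $\nabla\cdot\mathbf A=0$, under which
\begin{equation}\label{A:8}
  \cL A=\bigl(\Delta A_0,\ \square\mathbf A+\nabla\partial_tA_0\bigr).
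\end{equation}
The system is also invariant under the scaling $A(t,x)\to\kappa A(\kappa t,\kappa x)$, which preserves the $\dot H^{1/2}$ and $L^3$ norms of the potential. Thus $H^s$ with $s>\frac12$ and $L^p$ with $p>3$ are \emph{subcritical}. The energy corresponds to $s=1$.

Smooth solutions of Y-M exist globally, by Eardley and Moncrief \cite{EM}. Klainerman and Machedon used the null structure of the bilinear terms to solve the Cauchy problem at finite energy, first for the abelian Maxwell-Klein-Gordon system (M-K-G) \cite{KM1} and then for Y-M \cite{KM2}; see also Oh \cite{Oh}. Selberg and Tesfahun found such a structure in Lorenz gauge for both systems \cite{ST1,ST2}. Below the energy, Tao \cite{Tao} treated Y-M with small data in $H^s$ for $s>\frac34$, and Gavrus \cite{Gavrus} obtained global results. For M-K-G, Machedon and Sterbenz \cite{MS} reached every $s>\frac12$.

A contraction argument gives uniqueness only in the auxiliary space where it is carried out. One speaks of \emph{unconditional uniqueness} if the solution is the only one that is continuous in time with values in the data space. For M-K-G at finite energy this was proved by Masmoudi and Nakanishi \cite{MN} in Coulomb gauge and by Selberg and Tesfahun \cite{ST1} in Lorenz gauge; see also Zhou \cite{Zhou}. Pecher \cite{Pecher} extended it to a range of $s<1$. These proofs improve the regularity of an arbitrary solution step by step, and subcriticality supplies the gain at each step. Since the nonlinear terms of both systems make sense as soon as $s\ge\frac12$, it is natural to ask whether subcriticality is enough.

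We prove that for Y-M it is not. A field can arise from the vacuum and return to it, all within a bounded region of space-time, while its potential stays small in $H^s\cap L^p$ with $s>\frac12$ and $p$ as large as we please. This is not an effect of the gauge. For the Navier-Stokes equations, the constructions in \cite{BV,CL} work on the supercritical side of scaling, and so does Christ's example \cite{Christ} for the cubic Schr\"odinger equation. We know of no earlier example of non-uniqueness modulo gauge for Y-M at subcritical regularity.

The results are stated in section \ref{M}. In section \ref{N} we compute the current carried by a lattice of wave packets, and the field which this current generates. Sections \ref{L} and \ref{LL} use these objects to reduce the defect of a given potential. The iteration is carried out in section \ref{G}, and section \ref{U} contains the proof of uniqueness at $p=\infty$.

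Notation: $H^s$ and $L^p$ are spaces on $\R^3$ unless another domain is indicated, and $\T=\R/\Z$. The space $W^{-1,p}$, $1\le p\le\infty$, consists of the sums $f_0+\partial_jf^j$ with $f_0,f^j\in L^p$, and its norm is the infimum of $\norm{f_0}_{L^p}+\sum_j\norm{f^j}_{L^p}$. Norms in $C^j$ involve all space-time derivatives of order at most $j$. We put $\angles{\xi}=(1+\abs{\xi}^2)^{1/2}$. The constant in $X\lesssim Y$ or $X=O(Y)$ may depend on $G$, on the exponents $p$ and $s$, and on a fixed bounded open set $\Omega\subset\R^{1+3}$, but never on the large parameters of the construction.

\section{The main result}\label{M}

Let $\cH^s$ be the space of potentials $a\in C(\R;H^s)\cap C^1(\R;H^{s-1})$, and $\cW^p$ the space of potentials $a\in C(\R;L^p)\cap C^1(\R;W^{-1,p})$, for which, respectively,
\begin{align*}
  \norm{a}_{\cH^s}&=\sup_t\bigl(\norm{a(t)}_{H^s}+\norm{\partial_ta(t)}_{H^{s-1}}\bigr),\\
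  \norm{a}_{\cW^p}&=\sup_t\bigl(\norm{a(t)}_{L^p}+\norm{\partial_ta(t)}_{W^{-1,p}}\bigr)
\end{align*}
is finite. The same notation is used on bounded time intervals.

Suppose that $s\ge\frac12$ and that $\bar A$ is smooth. Multiplication is continuous from $H^{1/2}\times H^{-1/2}$ to distributions, and $H^{1/2}\subset L^3$. Hence every term in \eqref{A:4} is defined for $A=\bar A+a$ with $a\in\cH^s$, and
\begin{equation}\label{M:10}
  a\mapsto\cR(\bar A+a)\quad\text{is continuous from $\cH^s$ to $\mathcal D'(\R^{1+3})$.}
\end{equation}

\begin{definition}
Such an $A$ is a \emph{weak solution} if $\cR(A)=0$ as a distribution. Two potentials are \emph{gauge equivalent} if they are related by \eqref{A:6} for some $G$-valued $U\in W^{1,1}_{\mathrm{loc}}(\R^{1+3})$.
\end{definition}

Our main result is the following.

\begin{theorem}\label{M:Thm1}
For every $p\in[3,\infty)$ there is an $s>\frac12$ with the following property. Let $\bar A$ be a smooth solution of Y-M on $\R^{1+3}$, let $\Omega\subset\R^{1+3}$ be open and nonempty, and let $\varepsilon>0$. Then there exists $a\in\cH^s\cap\cW^p$, compactly supported in $\Omega$, with
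$$
  \nabla\cdot\mathbf a=0,\qquad\norm{a}_{\cH^s}+\norm{a}_{\cW^p}<\varepsilon,
$$
such that $\bar A+a$ is a weak solution of Y-M which is not gauge equivalent to $\bar A$.
\end{theorem}

Taking $\Omega\subset\{t>0\}$, we see that uniqueness modulo gauge fails for the Cauchy data of every smooth solution. If $\bar A$ is in Coulomb gauge, then so is $\bar A+a$. For $\bar A=0$ the proof gives compactly supported solutions with nonzero curvature.

Theorem \ref{M:Thm1} is obtained together with a statement in which $\bar A$ need not solve any equation.

\begin{theorem}\label{M:Thm2}
Let $p$ and $s$ be as in Theorem \ref{M:Thm1}. Let $\bar A$ be a smooth potential whose defect has compact support in an open set $\Omega$, and let $\varepsilon>0$. Then there exists $a\in\cH^s\cap\cW^p$, compactly supported in $\Omega$, such that $\nabla\cdot\mathbf a=0$, $\norm{a}_{\cW^p}<\varepsilon$, and $\bar A+a$ is a weak solution of Y-M.
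\end{theorem}

In particular, every smooth compactly supported potential is a limit of solutions in $\cW^p$. The third result shows that the restriction $p<\infty$ is necessary, already for $\bar A=0$.

\begin{theorem}\label{M:Thm3}
Given $s\in(\frac12,1)$, there is an $\varepsilon_0>0$ with the following property. Let $\bar A$ be a smooth solution of Y-M on $[0,t_*]\times\R^3$ such that $\bar A$ and $\partial\bar A$ are bounded, $F(\bar A)\in L_t^\infty L_x^3$, and $\norm{\bar A}_{L_t^\infty L_x^3}\le\varepsilon_0$. Let $\bar A+a$ be a weak solution with $a\in\cH^s$, $\nabla\cdot\mathbf a=0$ and $(a,\partial_ta)\vert_{t=0}=0$. If
\begin{equation}\label{M:20}
  \int_0^{t_*}\bigl(\norm{a(t)}_{L^\infty}+\norm{\partial_ta(t)}_{W^{-1,\infty}}\bigr)\,dt<\infty,
\end{equation}
then $a=0$.
\end{theorem}

The smallness of $\bar A$ in $L^3$ serves only to make the Coulomb condition fix the gauge.

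\begin{remark}
Theorem \ref{M:Thm1} extends to every compact group with non-abelian Lie algebra, since the central part of the potential decouples. Setting the scalar field equal to zero, it also gives non-uniqueness for the Yang-Mills-Higgs system, which is the non-abelian form of M-K-G.
\end{remark}

\begin{remark}
The theorems are sharp in $p$, but we make no such claim for $s$. The proof gives a very small value of $s-\frac12$, and says nothing about finite energy. It shows that any local theory for Y-M near the scaling exponent must include an auxiliary condition for uniqueness. We do not obtain the Lorenz gauge. Nor do we treat M-K-G itself: we only have a way of cancelling errors in the equation for the gauge field, and for Y-M that is the whole system.
\end{remark}

The proof of Theorems \ref{M:Thm1} and \ref{M:Thm2} is by convex integration, in the tradition of Nash \cite{Nash} and De Lellis and Sz\'ekelyhidi \cite{DLS}. We use concentration to make linear errors small in $L^1$, as in Buckmaster and Vicol \cite{BV} and Modena and Sz\'ekelyhidi \cite{MoS}. Our building blocks move along disjoint tubes, like the Mikado flows of \cite{DS} and the intermittent jets of \cite{BCV}. The idea that high-frequency waves act as a source for the slowly varying field is classical in geometric optics; see \cite{CBG} for Y-M and \cite{Burnett} for gravity.

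Three observations allow the method to pass the scaling threshold here.
\begin{itemize}
\item A Yang-Mills wave packet carries a mean current whose $L^1$ norm is the square of its $H^{1/2}$ norm. Currents of this kind span all possible defects, so cancelling a defect of size $\delta$ in $L^1$ costs $\delta^{1/2}$ in $H^{1/2}$.
\item If the packets have the dimensions $\lambda^{-1}\times\lambda^{-1/2}\times\lambda^{-1/2}$ and are sparse enough, their amplitudes can be prescribed freely, at the price of an error which is a negative power of $\lambda$ in $L^1$. This power gain is what yields $s>\frac12$.
\item The oscillating part of the current travels at the speed of light, so it resonates with $\square$. In Coulomb gauge it nevertheless has a small, localized inverse image under $\cL$.
\end{itemize}

\section{Self-interaction of wave packets}\label{N}

In Coulomb gauge, the divergence-free part of the term $[A^j,\nabla A_j]$ in \eqref{A:4} is $\Delta^{-1}\nabla\times$ applied to a null form. When two high frequencies produce a low one, the gain from the null form is spent on the operator $\Delta^{-1}\nabla\times$. It is this interaction that we exploit.

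Throughout this section $N$ and $k$ are large integers, and
\begin{equation}\label{N:10}
  k\ge N^2,\qquad\lambda=Nk^3,\qquad s=\tfrac12+\beta,\qquad0<\beta\le\tfrac1{100}.
\end{equation}
In particular $\lambda\le k^4$. The coefficients $\alpha,\gamma,g$ below are smooth real functions, compactly supported in $\Omega$, with $C^4$ norms at most $M$.

Let $\omega$ be a coordinate unit vector or its negative. Put $u=\omega\cdot x-t$, and let $y\in\R^2$ denote the two coordinates of $x$ transverse to $\omega$. The covector $\ell=\partial u=(-1,\omega)$ is null. On functions of $(u,y)$ we have
\begin{equation}\label{N:20}
  \partial_t=-\partial_u,\qquad\Delta=\partial_u^2+\Delta_y,\qquad\square=\Delta_y.
\end{equation}

\subsection{The current of a lattice of packets}
Fix real functions $f,\tilde f\in C_c^\infty(-1,1)$, and a real smooth function $h$ supported in the unit disc of $\R^2$, such that
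$$
  \int_\R(f\tilde f'-\tilde ff')=1,\qquad\int_{\R^2}\abs{\nabla h}^2=1.
$$
Given $\theta\in[0,1)$, define the $k^{-1}$-periodic functions
$$
  f_\lambda(u)=\sum_{n\in\Z}f\Bigl(\lambda\Bigl(u-\frac nk\Bigr)\Bigr),
  \qquad
  h_\lambda(y)=\sum_{n\in\Z^2}h\Bigl(\lambda^{1/2}\Bigl(y-\frac{n+(\theta,\theta)}k\Bigr)\Bigr),
$$
and define $\tilde f_\lambda$ in the same way as $f_\lambda$. Let $S\subset\R^{1+3}$ be the union of the supports of $f_\lambda h_\lambda$ and $\tilde f_\lambda h_\lambda$. At any fixed time,
\begin{equation}\label{N:30}
  \text{$S$ occupies a fraction $O(k^3\lambda^{-2})=O\bigl((N\lambda)^{-1}\bigr)$ of each cube of side $k^{-1}$.}
\end{equation}
The two functions
$$
  \rho_\parallel(u)=k^{-1}(f_\lambda\tilde f_\lambda'-\tilde f_\lambda f_\lambda'),
  \qquad
  \rho_\perp(y)=k^{-2}\abs{\nabla h_\lambda}^2
$$
have mean value one, and $\norm{\rho_\parallel}_{L^1(\T)}\lesssim1$. We write $\rho=\rho_\parallel\rho_\perp$.

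Given $X,Y\in\mathfrak g$, the lattice of packets is the potential
\begin{equation}\label{N:40}
  W_0=0,\qquad
  \mathbf W=k^{-3/2}\,\nabla(wh_\lambda)\times\omega,
  \qquad
  w=\alpha f_\lambda X+\gamma\tilde f_\lambda Y.
\end{equation}
Being a curl, $\mathbf W$ is divergence-free. It is also orthogonal to $\omega$.

\begin{lemma}\label{N:Lemma1}
The potential $W$ is supported in $S\cap\Omega$, and
\begin{align}
  \label{N:50}
  \abs{\partial^jW}&\lesssim MN^{1/2}\lambda^j\qquad(0\le j\le3),\\
  \label{N:52}
  \abs{W}+\lambda^{-1}\abs{\partial W}&\lesssim N^{1/2}\bigl(\abs{\alpha}+\abs{\gamma}+M\lambda^{-1/2}\bigr),\\
  \label{N:54}
  \abs{\cL W}&\lesssim MN^{1/2}\lambda,\\
  \label{N:56}
  \bigl\lvert\cQ(W,W)+\alpha\gamma[X,Y]\rho\,\ell\bigr\rvert&\lesssim M^2N\lambda^{1/2}.
\end{align}
The left hand side of \eqref{N:56} also vanishes outside $S\cap\Omega$.
\end{lemma}

\begin{proof}
Only the transverse part of the gradient contributes to \eqref{N:40}. A derivative of $f_\lambda$ or $\tilde f_\lambda$ costs $\lambda$, a derivative of $h_\lambda$ costs $\lambda^{1/2}$, and $k^{-3/2}\lambda^{1/2}=N^{1/2}$. This gives \eqref{N:50}. It also shows that
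\begin{equation}\label{N:60}
\begin{aligned}
  \mathbf W&=k^{-3/2}\,w\,\nabla h_\lambda\times\omega+O(MN^{1/2}\lambda^{-1/2}),\\
  \partial_\nu\mathbf W&=\ell_\nu\,k^{-3/2}\,w'\,\nabla h_\lambda\times\omega+O(MN^{1/2}\lambda^{1/2}),
\end{aligned}
\end{equation}
where $w'=\alpha f_\lambda'X+\gamma\tilde f_\lambda'Y$. These two formulas imply \eqref{N:52}.

By \eqref{A:8}, $\cL W=(0,\square\mathbf W)$. With $\Psi=f_\lambda h_\lambda$, we get from \eqref{N:20} that
$$
  \square(\alpha\Psi)=\alpha\Delta_y\Psi+2\partial^\mu\alpha\,\partial_\mu\Psi+\Psi\square\alpha.
$$
The right hand side is $O(M\lambda)$, and its transverse gradient is $O(M\lambda^{3/2})$. The same holds for $\gamma\tilde f_\lambda h_\lambda$, and \eqref{N:54} follows.

Since $W_0=0$ and $\mathbf W\cdot\omega=0$, the first two terms of $\cQ(W,W)$ in \eqref{A:4} contain only transverse derivatives. By \eqref{N:60} they are $O(M^2N\lambda^{1/2})$. Up to an error of the same size, the third term equals
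$$
  -\ell_\nu\,k^{-3}[w,w']\abs{\nabla h_\lambda}^2.
$$
As $[w,w']=\alpha\gamma(f_\lambda\tilde f_\lambda'-\tilde f_\lambda f_\lambda')[X,Y]$, this proves \eqref{N:56}.
\end{proof}

By \eqref{N:30} and \eqref{N:54}, the linear error $\cL W$ is $O(MN^{-1/2})$ in $L^1$, while the amplitude of $W$ is $O(MN^{1/2})$. To make the error small we must let the amplitude grow, but it can be an arbitrarily small power of $\lambda$. This explains the range $p<\infty$.

\subsection{The field of the oscillating current}
The current in \eqref{N:56} is not close to its mean in $L^1$. We shall cancel the difference by solving Maxwell's equations with the source $\sigma\ell$, where $\sigma=\rho-1$. Regard $\sigma$ as a function of $(u,y)\in\T^3$ with mean zero, and set
$$
  V_0=-\Delta^{-1}\sigma,
  \qquad
  \mathbf V=-\Delta^{-1}\Delta_y^{-1}(\nabla\sigma\times\omega).
$$
The second formula makes sense because $\nabla\sigma\times\omega$ has no Fourier modes independent of $y$. Using \eqref{N:20} and the identity $\nabla\times(\nabla\sigma\times\omega)=\nabla\partial_u\sigma-\omega\Delta\sigma$, we find
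\begin{equation}\label{N:70}
  \Delta V_0=-\sigma,
  \qquad
  \square(\nabla\times\mathbf V)+\nabla\partial_tV_0=\sigma\omega.
\end{equation}
By \eqref{A:8}, this says that $\cL(V_0,\nabla\times\mathbf V)=\sigma\ell$. Note that the modes of $\sigma$ which depend on $u$ alone, and which lie in the kernel of $\square$, enter only through $V_0$.

\begin{lemma}\label{N:Lemma2}
Let $\cV$ be any component of $V_0$, $\mathbf V$ or $\nabla\mathbf V$. Then
\begin{align}
  \label{N:80}
  \norm{\nabla^j\cV}_{L^\infty}&\lesssim k^{-1}\lambda^j\qquad(0\le j\le3),\\
  \label{N:82}
  \norm{\cV}_{H^s(\T^3)}&\lesssim k^{-1},\\
  \label{N:84}
  \norm{\nabla\cV}_{L^1(\T^3)}&\lesssim k^{-1}\log\lambda.
\end{align}
\end{lemma}

\begin{proof}
The frequencies of $\sigma$ are the nonzero points $\xi=(\zeta,\eta)\in2\pi k\Z\times2\pi k\Z^2$. The Fourier coefficients of $\rho_\parallel$ and $\rho_\perp$ are, up to unimodular factors, values of fixed Schwartz functions at $\zeta/\lambda$ and $\eta/\lambda^{1/2}$. Hence
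$$
  \abs{\widehat\cV(\xi)}\lesssim
  \frac{\angles{\zeta/\lambda}^{-10}\angles{\eta/\lambda^{1/2}}^{-10}}{\abs{\xi}\,(k+\abs{\eta})}.
$$
We also have $k+\abs{\zeta}\lesssim\abs{\xi}\lesssim\lambda\angles{\zeta/\lambda}\angles{\eta/\lambda^{1/2}}$. So for $j\le3$,
$$
  \lambda^{-j}\sum_\xi\abs{\xi}^j\abs{\widehat\cV}
  \lesssim\sum_\zeta\frac{\angles{\zeta/\lambda}^{-7}}{k+\abs{\zeta}}
  \sum_\eta\frac{\angles{\eta/\lambda^{1/2}}^{-7}}{k+\abs{\eta}}
  \lesssim\frac{\log\lambda}{k}\cdot\frac{\lambda^{1/2}}{k^2}
  =\frac{N^{1/2}\log\lambda}{k^{3/2}}.
$$
Similarly,
$$
  \sum_\xi\abs{\xi}^{2s}\abs{\widehat\cV}^2
  \lesssim\sum_\zeta\frac{\angles{\zeta/\lambda}^{-20}}{(k+\abs{\zeta})^{1-2\beta}}
  \sum_\eta\frac{\angles{\eta/\lambda^{1/2}}^{-20}}{(k+\abs{\eta})^2}
  \lesssim\frac{\lambda^{2\beta}(\log\lambda)^2}{k^3}.
$$
In view of \eqref{N:10}, these bounds imply \eqref{N:80} and \eqref{N:82}.

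For \eqref{N:84} it remains to consider $\nabla V_0$ and $\nabla^2\mathbf V$. We estimate them in the stronger norm $L^1_uL^2_y$. Write
$$
  \sigma=(\rho_\parallel-1)+\sum_{m=k,2k,4k,\dots}\rho_\parallel\rho_m,
$$
where $\rho_m$ is the part of $\rho_\perp$ with frequencies $2\pi m\le\abs{\eta}<4\pi m$. Then
\begin{equation}\label{N:90}
  \sum_mm^{-1}\norm{\rho_m}_{L^2(\T^2)}\lesssim\sum_mk^{-1}\angles{m/\lambda^{1/2}}^{-10}\lesssim k^{-1}\log\lambda.
\end{equation}

The term $\rho_\parallel-1$ does not contribute to $\mathbf V$. It has mean zero and period $k^{-1}$, and is bounded in $L^1(\T)$, so its contribution to $\nabla V_0$ is $O(k^{-1})$ pointwise.

On a mode $e^{i\eta\cdot y}$ with $\eta\ne0$, the operator $\Delta^{-1}$ is convolution in $u\in\R$ with $-e^{-\abs{\eta}\abs{u}}/(2\abs{\eta})$. By the theorems of Plancherel and Minkowski,
$$
  \norm{\nabla\Delta^{-1}(\rho_\parallel\rho_m)(u,\cdot)}_{L^2_y}
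  \lesssim\norm{\rho_m}_{L^2}\int_\R\abs{\rho_\parallel(u-v)}e^{-m\abs{v}}\,dv.
$$
Integrating over $u\in\T$ and using \eqref{N:90}, we obtain the bound for $\nabla V_0$.

The operator $\nabla_y\nabla_y\Delta_y^{-1}$ is bounded on $L^2_y$, so the same estimate covers $\nabla_y\nabla\mathbf V$. Finally, $\partial_u^2\mathbf V=\Delta\mathbf V-\Delta_y\mathbf V$, and
$$
  \Delta\mathbf V=-\sum_m\rho_\parallel\,\Delta_y^{-1}\nabla\rho_m\times\omega
$$
is controlled directly by \eqref{N:90}.
\end{proof}

Given $T\in\mathfrak g$, we localize this field by setting
\begin{equation}\label{N:100}
  Z_0=gV_0T,\qquad\mathbf Z=\nabla\times(g\mathbf V)\,T.
\end{equation}
Then $Z$ is supported in the support of $g$, and $\nabla\cdot\mathbf Z=0$.

\begin{lemma}\label{N:Lemma3}
We have
\begin{gather}
  \label{N:110}
  \norm{Z}_{L^\infty_{t,x}}+\norm{Z}_{L^\infty_tH^s}+\lambda^{-3}\norm{Z}_{C^3}\lesssim Mk^{-1},\\
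  \label{N:112}
  \norm{\partial Z}_{L^\infty_tL^1_x}+\norm{\cL Z-gT\sigma\ell}_{L^\infty_tL^1_x}\lesssim MN^{-1}.
\end{gather}
\end{lemma}

\begin{proof}
Each component of $Z$ is a sum of products $c\cV$, where $\cV$ is as in Lemma \ref{N:Lemma2} and $c$ is a constant multiple of $g$ or of one of its first derivatives. Interpolation between $L^2$ and $H^1$ gives $\norm{c\cV}_{H^s}\lesssim\norm{c}_{C^1}\norm{\cV}_{H^s(\T^3)}$ at each time. So \eqref{N:110} follows from \eqref{N:80} and \eqref{N:82}.

Now expand $\cL Z$ by \eqref{A:8} and the Leibniz rule. By \eqref{N:70}, the terms in which $g$ is not differentiated add up to $gT\sigma\ell$. In each remaining term, $V_0$ is differentiated at most once and $\mathbf V$ at most twice. These terms, and also $\partial Z$, are therefore $O(Mk^{-1}\log\lambda)$ in $L^1$, by \eqref{N:80} and \eqref{N:84}. Since $k^{-1}\log\lambda\lesssim k^{-1/2}\le N^{-1}$, we get \eqref{N:112}.
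\end{proof}

\section{Reduction of the defect, part I}\label{L}

The perturbations in Theorems \ref{M:Thm1} and \ref{M:Thm2} may be sought in a bounded subset of $\Omega$. We may therefore assume that $\Omega$ is bounded and, by H\"older's inequality, that $p\ge3$ is an integer. Set
\begin{equation}\label{L:10}
  b=240(3p+1),\qquad\beta=\frac1{16b^2},\qquad s=\frac12+\beta.
\end{equation}
One step of the iteration is described by the next result.

\begin{proposition}\label{L:Prop}
Let $\Lambda$ be an integer which is sufficiently large in terms of $G$, $p$ and $\Omega$, and let $\Lambda^{-1}\le\delta\le\Lambda$. Let $K$ be a compact set whose closed $\Lambda^{-1}$-neighbourhood $K'$ lies in $\Omega$. Suppose that $A$ is a smooth potential, that $\cR(A)$ is supported in $K$, and that
$$
  \norm{A}_{C^3(\Omega)}\le\Lambda,\qquad\norm{\cR(A)}_{L^\infty_tL^1_x}\le\delta.
$$
Then there is a smooth potential $B$, supported in $K'$, such that $\nabla\cdot\mathbf B=0$ and
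\begin{align}
  \label{L:20}
  \norm{B}_{\cH^s}&\lesssim\delta^{1/2}\Lambda^{b\beta},\\
  \label{L:22}
  \norm{B}_{\cW^p}&\le\Lambda^{-1},\\
  \label{L:24}
  \norm{A+B}_{C^3(\Omega)}&\le\Lambda^{4b},\\
  \label{L:26}
  \norm{\cR(A+B)}_{L^\infty_tL^1_x}&\le\Lambda^{-1}.
\end{align}
\end{proposition}

In this section we define $B$ and prove \eqref{L:20}--\eqref{L:24}. The estimate \eqref{L:26} is proved in the next section. We use section \ref{N} with
\begin{equation}\label{L:30}
  M=\Lambda^{40},\qquad N=M^6,\qquad k=N^p,\qquad\lambda=Nk^3=\Lambda^b.
\end{equation}

\subsection{Decomposition of the defect}
Write $R=\cR(A)$, so that $\norm{R}_{C^1}\lesssim\Lambda^3$. Let $R^\sharp$ be a mollification of $R$ in space-time at the scale $\Lambda^{-5}$. Then
\begin{equation}\label{L:40}
  \norm{R-R^\sharp}_{L^\infty_tL^1_x}\lesssim\Lambda^{-2},\qquad
  \norm{R^\sharp}_{L^\infty_tL^1_x}\le\delta,\qquad
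  \abs{\partial^jR^\sharp}\lesssim\Lambda^{3+5j}.
\end{equation}

The four null covectors $(-1,\omega)$ with $\omega\in\{e_1,-e_1,e_2,e_3\}$ form a basis of $\R^4$. Since $\mathfrak g$ is semisimple, it has a basis consisting of commutators. The products of elements of these two bases give a decomposition
\begin{equation}\label{L:50}
  R^\sharp=\sum_{i\in I}g_iT_i\,\ell_i,\qquad T_i=[X_i,Y_i],\qquad\ell_i=(-1,\omega_i).
\end{equation}
Here the finite set $I$ and the elements $X_i,Y_i,\omega_i$ are fixed once and for all, and the real functions $g_i$ depend linearly on $R^\sharp$.

Choose a cutoff $0\le\chi\le1$ which equals one on the support of $R^\sharp$, is supported in $K'$, and satisfies $\abs{\partial^j\chi}\lesssim\Lambda^j$. Put
$$
  \alpha_i=\delta^{1/2}\chi\,\angles{g_i/\delta}^{1/2},
  \qquad
  \gamma_i=\delta^{-1/2}g_i\,\angles{g_i/\delta}^{-1/2}.
$$
Then
\begin{equation}\label{L:60}
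  \alpha_i\gamma_i=g_i,\qquad\alpha_i^2+\gamma_i^2\lesssim\delta+\abs{g_i}.
\end{equation}
The functions $\angles{r}^{1/2}$ and $r\angles{r}^{-1/2}$ have bounded derivatives of every positive order, and $\abs{\partial^j(g_i/\delta)}\lesssim\Lambda^{4+5j}$. By the chain rule, the $C^4$ norms of $\alpha_i$, $\gamma_i$ and $g_i$ are $O(\Lambda^{37})$. For large $\Lambda$ they are therefore at most $M$.

\subsection{Definition of the perturbation}
Fix distinct numbers $\theta_i\in[0,1)$, $i\in I$. Let $W_i$ and $Z_i$ be the potentials \eqref{N:40} and \eqref{N:100} built from $\omega_i,\theta_i,X_i,Y_i,T_i$ and $\alpha_i,\gamma_i,g_i$. Let $S_i$, $\rho_i$ and $\sigma_i$ have the corresponding meanings. We define
$$
  B=W+Z,\qquad W=\sum_{i\in I}W_i,\qquad Z=\sum_{i\in I}Z_i.
$$
Then $B$ is supported in $K'$, and $\nabla\cdot\mathbf B=0$.

The sets $S_i$ are pairwise disjoint. Indeed, for $i\ne i'$ there is a coordinate $x^j$ which is transverse to both $\omega_i$ and $\omega_{i'}$. Modulo $\Z$, the number $kx^j$ is within $k\lambda^{-1/2}\le k^{-1/2}$ of $\theta_i$ on $S_i$, and within the same distance of $\theta_{i'}$ on $S_{i'}$. For large $k$ these conditions are incompatible.

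\subsection{Size of the perturbation}
By \eqref{N:50} and \eqref{N:110}, $\norm{B}_{C^3}\lesssim MN^{1/2}\lambda^3$. This implies \eqref{L:24}, since $\Lambda^{4b}=\lambda^4$.

Next, $\lambda^{1/p}\ge N^3$. So \eqref{N:30}, \eqref{N:50} and \eqref{N:110} give
\begin{equation}\label{L:70}
  \norm{W_i}_{L^\infty_tL^p_x}+\norm{Z_i}_{L^\infty_tL^p_x}
  \lesssim MN^{1/2}(N\lambda)^{-1/p}+Mk^{-1}\lesssim MN^{-1}.
\end{equation}
To handle the time derivative, note that $\partial_t+\omega_i\cdot\nabla$ annihilates the periodic functions in $W_i$ and $Z_i$. Hence
\begin{equation}\label{L:72}
  \partial_t(W_i+Z_i)=-\omega_i\cdot\nabla(W_i+Z_i)+B_i^\flat,
\end{equation}
where $B_i^\flat$ is obtained from $W_i+Z_i$ by applying $\partial_t+\omega_i\cdot\nabla$ to $\alpha_i$, $\gamma_i$ and $g_i$. The proof of \eqref{L:70} uses only one derivative of the coefficients, so
\begin{equation}\label{L:74}
  \norm{B_i^\flat}_{L^\infty_tL^2_x}\lesssim\norm{B_i^\flat}_{L^\infty_tL^p_x}\lesssim MN^{-1}.
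\end{equation}
As $MN^{-1}=\Lambda^{-200}$, we obtain \eqref{L:22}.

For \eqref{L:20} we need a bound which reflects the size of the defect. By \eqref{N:52}, \eqref{L:60} and the inequality $M^2\le\lambda\delta$,
$$
  \abs{W_i}^2+\lambda^{-2}\abs{\partial W_i}^2\lesssim N(\delta+\abs{g_i})\,\mathbf 1_{S_i\cap\Omega}.
$$
Fix the time and divide $\R^3$ into cubes of side $k^{-1}$. On each cube, $\abs{g_i}$ exceeds its average by at most $O(Mk^{-1})$, and $Mk^{-1}\le\delta$. Summing over the cubes that meet $\Omega$, and using \eqref{N:30} and \eqref{L:40}, we get
$$
  \norm{W_i(t)}_{L^2}^2+\lambda^{-2}\norm{\nabla W_i(t)}_{L^2}^2
  \lesssim N(N\lambda)^{-1}\bigl(\delta+\norm{g_i(t)}_{L^1}\bigr)\lesssim\delta\lambda^{-1}.
$$
By interpolation, $\norm{W_i}_{L^\infty_tH^s}\lesssim\delta^{1/2}\lambda^{s-1/2}=\delta^{1/2}\Lambda^{b\beta}$. The bounds \eqref{N:110} for $Z_i$ and \eqref{L:74} for $B_i^\flat$ are smaller than this. Together with \eqref{L:72} they prove \eqref{L:20}.

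\section{Reduction of the defect, part II}\label{LL}

We now prove \eqref{L:26}. In this section $\norm{\cdot}$ denotes the norm of $L^\infty_tL^1_x$.

Since the $S_i$ are disjoint, $\cQ(W,W)=\sum_i\cQ(W_i,W_i)$. Moreover, by \eqref{L:50},
$$
  R^\sharp-\sum_ig_iT_i\rho_i\ell_i+\sum_ig_iT_i\sigma_i\ell_i=0.
$$
Subtracting this identity from the expansion of $\cR(A+B)$, we arrive at
\begin{equation}\label{LL:10}
\begin{aligned}
  \cR(A+B)&=(R-R^\sharp)+\cL W+\sum_i\bigl(\cL Z_i-g_iT_i\sigma_i\ell_i\bigr)\\
  &\quad+\sum_i\bigl(\cQ(W_i,W_i)+g_iT_i\rho_i\ell_i\bigr)\\
  &\quad+\cQ(W,Z)+\cQ(Z,W)+\cQ(Z,Z)\\
  &\quad+\cQ(A,B)+\cQ(B,A)+\cC(A+B)-\cC(A).
\end{aligned}
\end{equation}
The first term is $O(\Lambda^{-2})$ by \eqref{L:40}. We show that each of the others is $O(M^2N^{-1/2})$. From \eqref{N:30}, \eqref{N:50} and \eqref{N:112} we record that
\begin{equation}\label{LL:20}
  \norm{\partial W}\lesssim MN^{-1/2},\qquad\norm{\partial Z}\lesssim MN^{-1}.
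\end{equation}

\subsection{The linear terms}
By \eqref{N:30} and \eqref{N:54},
$$
  \norm{\cL W}\lesssim MN^{1/2}\lambda\,(N\lambda)^{-1}=MN^{-1/2}.
$$
The terms containing $\cL Z_i$ are $O(MN^{-1})$ by \eqref{N:112}.

\subsection{The terms $\cQ(W_i,W_i)$}
Since $\alpha_i\gamma_i=g_i$, the estimates \eqref{N:30} and \eqref{N:56} give
$$
  \norm{\cQ(W_i,W_i)+g_iT_i\rho_i\ell_i}\lesssim M^2N\lambda^{1/2}(N\lambda)^{-1}\le M^2N^{-1/2}.
$$

\subsection{The bilinear terms containing $Z$}
The third line of \eqref{LL:10} is bounded pointwise by a multiple of $\abs{Z}\abs{\partial W}+(\abs{W}+\abs{Z})\abs{\partial Z}$. By \eqref{N:50}, \eqref{N:110} and \eqref{LL:20}, its norm is
$$
  O\bigl(Mk^{-1}\cdot MN^{-1/2}+MN^{1/2}\cdot MN^{-1}\bigr)=O(M^2N^{-1/2}).
$$

\subsection{The remaining terms}
The last line of \eqref{LL:10} is supported in $\Omega$, and is bounded pointwise by a multiple of $\Lambda\abs{\partial B}+\Lambda^2\abs{B}+\abs{B}^3$. Since $p\ge3$, it follows from \eqref{L:70} and \eqref{LL:20} that its norm is
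$$
  O\bigl(\Lambda MN^{-1/2}+\Lambda^2MN^{-1}+M^3N^{-3}\bigr)=O(M^2N^{-1/2}).
$$

By \eqref{L:30}, $M^2N^{-1/2}=\Lambda^{-40}$. We conclude that $\norm{\cR(A+B)}\lesssim\Lambda^{-2}$, which gives \eqref{L:26} for large $\Lambda$. Proposition \ref{L:Prop} is proved.

\section{Non-uniqueness}\label{G}

\subsection{Proof of Theorem \ref{M:Thm2}}\label{G:10}
Let $K_0\subset\Omega$ be a compact set containing the support of $\cR(\bar A)$. Take an integer $\Lambda$ to which Proposition \ref{L:Prop} applies, and which is larger than
$$
  \norm{\bar A}_{C^3(\Omega)},\qquad\norm{\cR(\bar A)}_{L^\infty_tL^1_x},\qquad\frac2{\dist(K_0,\R^{1+3}\setminus\Omega)}.
$$
Put $\Lambda_0=\Lambda$ and $\delta_0=\max\bigl(\Lambda^{-1},\norm{\cR(\bar A)}_{L^\infty_tL^1_x}\bigr)$, and for $q\ge0$ put
$$
  \Lambda_{q+1}=\Lambda_q^{4b},\qquad\delta_{q+1}=\Lambda_q^{-1}.
$$
Let $K_{q+1}$ be the closed $\Lambda_q^{-1}$-neighbourhood of $K_q$. Since $\sum_q\Lambda_q^{-1}\le2/\Lambda$, all these sets lie in one compact subset of $\Omega$.

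Starting from $A^{(0)}=\bar A$, apply Proposition \ref{L:Prop} to $A^{(q)}$ with the parameters $\Lambda_q,\delta_q,K_q$. Call the resulting perturbation $B^{(q)}$, and set $A^{(q+1)}=A^{(q)}+B^{(q)}$. The defect of $A^{(q+1)}$ is supported in $K_{q+1}$, so by \eqref{L:24} and \eqref{L:26} the hypotheses hold again at the next step. For $q\ge1$, \eqref{L:10} and \eqref{L:20} give
$$
  \norm{B^{(q)}}_{\cH^s}\lesssim\Lambda_{q-1}^{-1/2}\Lambda_{q-1}^{4b^2\beta}=\Lambda_{q-1}^{-1/4}.
$$
Hence $a=\sum_{q\ge0}B^{(q)}$ converges in $\cH^s\cap\cW^p$, and
\begin{equation}\label{G:20}
  \norm{a}_{\cH^s}\lesssim\delta_0^{1/2}\Lambda^{b\beta}+\Lambda^{-1/4},
  \qquad
  \norm{a}_{\cW^p}\le2\Lambda^{-1}.
\end{equation}
The sum has compact support in $\Omega$ and satisfies $\nabla\cdot\mathbf a=0$. As $\cR(A^{(q)})\to0$ in $L^\infty_tL^1_x$, it follows from \eqref{M:10} that $\bar A+a$ is a weak solution. Taking $\Lambda>2/\varepsilon$ completes the proof.

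\subsection{Proof of Theorem \ref{M:Thm1}}
We first perturb $\bar A$ so as to increase the size of its curvature $\bar F=F(\bar A)$, and then correct the result to a solution. The inner product of two $\mathfrak g$-valued 2-forms is taken to be the sum of the inner products of their components.

If $\bar F$ does not vanish identically in $\Omega$, pick $z\in\Omega$ with $\bar F(z)\ne0$, and put $\Theta=\bar F$. Otherwise pick any $z\in\Omega$, and let $\Theta$ be a nonzero constant 2-form. The potential $\frac12\Theta_{\mu\nu}(z)(x^\mu-z^\mu)$ has a divergence-free spatial part, which is the curl of a polynomial. Cutting off this polynomial and the temporal component, we get $c\in C_c^\infty(\Omega)$ with
$$
  \nabla\cdot\mathbf c=0,\qquad c(z)=0,\qquad(\partial_\mu c_\nu-\partial_\nu c_\mu)(z)=\Theta_{\mu\nu}(z).
$$
Let $\dot F$ be the derivative of $F(\bar A+\tau c)$ with respect to $\tau$ at $\tau=0$. Then $\dot F(z)=\Theta(z)$. So if $\psi$ is the product of $\Theta$ with a nonnegative bump function supported close enough to $z$, we have
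\begin{equation}\label{G:30}
  \int\angles{\bar F,\psi}=\int\abs{\bar F}\abs{\psi},
  \qquad
  \int\angles{\dot F,\psi}>0.
\end{equation}

From now on, constants may depend on $\bar A$, $c$ and $\psi$. For small $\tau>0$, the defect of $\bar A+\tau c$ is $O(\tau)$ and is supported in the support of $c$. Apply subsection \ref{G:10} to this potential with $\Lambda=\lceil\tau^{-2}\rceil$. By \eqref{G:20} we obtain a weak solution $A=\bar A+\tau c+a_\tau$ with
$$
  \norm{a_\tau}_{\cH^s}\lesssim\tau^{1/2-2b\beta},\qquad\norm{a_\tau}_{\cW^p}\lesssim\tau^2.
$$
Since $2b\beta<\frac12$, the perturbation $a=\tau c+a_\tau$ tends to zero in $\cH^s\cap\cW^p$ as $\tau\to0$. It has compact support in $\Omega$, and $\nabla\cdot\mathbf a=0$. Moving the derivatives in $F(A)$ onto $\psi$, we also find
$$
  \int\angles{F(A),\psi}=\int\angles{\bar F,\psi}+\tau\int\angles{\dot F,\psi}+O(\tau^2).
$$
By \eqref{G:30}, therefore,
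\begin{equation}\label{G:40}
  \int\angles{F(A),\psi}>\int\abs{\bar F}\abs{\psi}\qquad\text{for all small $\tau>0$.}
\end{equation}

Suppose that $A$ were obtained from $\bar A$ by a gauge transformation $U$. Then $\partial U=U\bar A-AU$ is locally square integrable, so $U$ and $U^{-1}$ are bounded functions in $W^{1,2}_{\mathrm{loc}}$. For such functions, mollification shows that
$$
  \partial_\mu(\partial_\nu U\,U^{-1})-\partial_\nu(\partial_\mu U\,U^{-1})
  =\partial_\nu U\,\partial_\mu U^{-1}-\partial_\mu U\,\partial_\nu U^{-1}.
$$
With this identity the usual computation goes through, and gives $F(A)=U\bar FU^{-1}$. Thus $F(A)$ is a function with $\abs{F(A)}=\abs{\bar F}$ almost everywhere. This contradicts \eqref{G:40}, and Theorem \ref{M:Thm1} is proved.

\section{Uniqueness of bounded solutions}\label{U}

We prove Theorem \ref{M:Thm3} by an energy estimate in $H^{s-1}$ for the difference of the curvatures,
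\begin{equation}\label{U:10}
  \Phi_{\mu\nu}=F_{\mu\nu}(\bar A+a)-\bar F_{\mu\nu}
  =\partial_\mu a_\nu-\partial_\nu a_\mu+[\bar A_\mu,a_\nu]+[a_\mu,\bar A_\nu]+[a_\mu,a_\nu].
\end{equation}
Let $t_0$ be the largest time such that $(a,\partial_ta)$ vanishes on $[0,t_0]$, and suppose that $t_0<t_*$. By continuity, there is a $t_1>t_0$ such that $\norm{a(t)}_{L^3}\le\varepsilon_0$ on $[t_0,t_1]$. It suffices to show that $a=0$ on this interval, to which we now restrict attention.

We write $P_n$, $n=1,2,4,\dots$, for inhomogeneous Littlewood-Paley projections in $x$. Their symbols are real, and are supported in $\abs{\xi}\le2$ for $n=1$ and in $n/2\le\abs{\xi}\le2n$ for $n\ge2$. We abbreviate $\Phi_n=P_n\Phi$.

\subsection{Control of the potential by the curvature}
For $v\in L^3$ we have
\begin{equation}\label{U:20}
  \norm{va}_{H^{s-1}}\lesssim\norm{v}_{L^3}\norm{\nabla a}_{H^{s-1}}.
\end{equation}
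Indeed, $\norm{\nabla a}_{H^{s-1}}$ controls $P_1a$ in $L^6$ and $a-P_1a$ in $H^s\subset L^{6/(3-2s)}$. The two products lie in $L^2$ and $L^{6/(5-2s)}$, and both of these spaces embed in $H^{s-1}$.

In particular $\Phi\in C_tH^{s-1}$. Since $\nabla\cdot\mathbf a=0$, the gradient $\nabla\mathbf a$ is obtained from $\nabla\times\mathbf a$ by a bounded Fourier multiplier. Likewise $\nabla a_0$ is the curl-free part of $\nabla a_0-\partial_t\mathbf a$. Thus \eqref{U:10} and \eqref{U:20} give
$$
  \norm{\nabla a}_{H^{s-1}}\lesssim\norm{\Phi}_{H^{s-1}}+\varepsilon_0\norm{\nabla a}_{H^{s-1}}.
$$
Choosing $\varepsilon_0$ small, we conclude that
\begin{equation}\label{U:30}
  \norm{\nabla a}_{H^{s-1}}\lesssim\norm{\Phi}_{H^{s-1}}.
\end{equation}

Let $\kappa(t)$ denote the integrand in \eqref{M:20}. Bernstein's inequality gives $\norm{P_n(va)}_{L^\infty}\lesssim n\norm{v}_{L^3}\norm{a}_{L^\infty}$, so it follows from \eqref{U:10} that
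\begin{equation}\label{U:40}
  \norm{\Phi_n}_{L^\infty}\lesssim n\kappa.
\end{equation}

\subsection{The energy estimate}
The Bianchi identity holds for $\bar A+a$, by approximation with smooth potentials as in \eqref{M:10}. Identify a curvature $F$ with the pair $(\mathbf E,\mathbf H)$, where $E_j=F_{j0}$ and $\mathbf H=(F_{23},F_{31},F_{12})$. The Bianchi identity and \eqref{A:2} then imply
$$
  \partial_tF+\mathcal DF=A*F,\qquad\mathcal D(\mathbf E,\mathbf H)=(-\nabla\times\mathbf H,\nabla\times\mathbf E),
$$
where $*$ is a fixed pointwise bilinear map. Subtracting the equations for the two solutions, we get
$$
  \partial_t\Phi+\mathcal D\Phi=\mathcal N\equiv\bar A*\Phi+a*\bar F+a*\Phi.
$$
The operator $\mathcal D$ is skew-adjoint, $\mathcal N\in C_tH^{-2}$, and $\Phi(t_0)=0$. Applying the $L^2$ energy identity to each $\Phi_n$ and summing, we obtain
\begin{equation}\label{U:50}
  \norm{\Phi(t)}_{H^{s-1}}^2\lesssim\int_{t_0}^t\sum_nn^{2s-2}\bigl\lvert\angles{P_n\Phi_n,\mathcal N}\bigr\rvert\,dt'.
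\end{equation}

By \eqref{U:20} and \eqref{U:30}, the first two terms of $\mathcal N$ satisfy
$$
  \norm{\bar A*\Phi+a*\bar F}_{H^{s-1}}\lesssim\bigl(\norm{\bar A}_{C^1}+\norm{\bar F}_{L^3}\bigr)\norm{\Phi}_{H^{s-1}}.
$$
Their contribution to the sum in \eqref{U:50} is therefore at most $C\norm{\Phi}_{H^{s-1}}^2$, with $C$ depending on $\bar A$.

For the term $a*\Phi$, let $\tilde a_m=\sum_{m/4\le m'\le4m}P_{m'}a$ and put
$$
  c_m=m^{s-1}\norm{\Phi_m}_{L^2},\qquad d_m=m^s\norm{\tilde a_m}_{L^2}.
$$
By \eqref{U:30},
$$
  \sum_mc_m^2+\sum_{m\ge16}d_m^2\lesssim\norm{\Phi}_{H^{s-1}}^2.
$$
Decompose $a*\Phi=\sum_ma*\Phi_m$. For $m\le8n$ we place $a$ in $L^\infty$, which gives
$$
  n^{2s-2}\bigl\lvert\angles{P_n\Phi_n,a*\Phi_m}\bigr\rvert\lesssim\kappa\,(m/n)^{1-s}c_nc_m.
$$
For $m\ge16n$, the Fourier supports allow us to replace $a$ by $\tilde a_m$. We then place $P_n\Phi_n$ in $L^\infty$ and use \eqref{U:40}, which gives
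$$
  n^{2s-2}\bigl\lvert\angles{P_n\Phi_n,a*\Phi_m}\bigr\rvert\lesssim\kappa\,(n/m)^{2s-1}d_mc_m.
$$
Since $\frac12<s<1$, both bounds sum over $m$ and $n$ to $O(\kappa\norm{\Phi}_{H^{s-1}}^2)$. Thus \eqref{U:50} yields
$$
  \norm{\Phi(t)}_{H^{s-1}}^2\le C\int_{t_0}^t\bigl(1+\kappa(t')\bigr)\norm{\Phi(t')}_{H^{s-1}}^2\,dt'.
$$
By \eqref{M:20} and Gr\"onwall's inequality, $\Phi=0$ on $[t_0,t_1]$. Then $\nabla a=0$ by \eqref{U:30}, and $a=0$ because $a(t)\in L^2$. This proves Theorem \ref{M:Thm3}.

\begin{thebibliography}{99}

\bibitem{BCV} T. Buckmaster, M. Colombo and V. Vicol, \emph{Wild solutions of the Navier-Stokes equations whose singular sets in time have Hausdorff dimension strictly less than 1}, J. Eur. Math. Soc. \textbf{24} (2022).

\bibitem{BV} T. Buckmaster and V. Vicol, \emph{Nonuniqueness of weak solutions to the Navier-Stokes equation}, Ann. of Math. \textbf{189} (2019).

\bibitem{Burnett} G. A. Burnett, \emph{The high-frequency limit in general relativity}, J. Math. Phys. \textbf{30} (1989).

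\bibitem{CL} A. Cheskidov and X. Luo, \emph{Sharp nonuniqueness for the Navier-Stokes equations}, Invent. Math. \textbf{229} (2022).

\bibitem{CBG} Y. Choquet-Bruhat and A. Greco, \emph{High frequency asymptotic solutions of Yang-Mills and associated fields}, J. Math. Phys. \textbf{24} (1983).

\bibitem{Christ} M. Christ, \emph{Nonuniqueness of weak solutions of the nonlinear Schr\"odinger equation}, arXiv:math/0503366.

\bibitem{DS} S. Daneri and L. Sz\'ekelyhidi, Jr., \emph{Non-uniqueness and h-principle for H\"older-continuous weak solutions of the Euler equations}, Arch. Ration. Mech. Anal. \textbf{224} (2017).

\bibitem{DLS} C. De Lellis and L. Sz\'ekelyhidi, Jr., \emph{Dissipative continuous Euler flows}, Invent. Math. \textbf{193} (2013).

\bibitem{EM} D. M. Eardley and V. Moncrief, \emph{The global existence of Yang-Mills-Higgs fields in 4-dimensional Minkowski space, I and II}, Comm. Math. Phys. \textbf{83} (1982).

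\bibitem{Gavrus} C. Gavrus, \emph{The gauge-invariant I-method for Yang-Mills}, arXiv:2208.01503.

\bibitem{KM1} S. Klainerman and M. Machedon, \emph{On the Maxwell-Klein-Gordon equation with finite energy}, Duke Math. J. \textbf{74} (1994).

\bibitem{KM2} S. Klainerman and M. Machedon, \emph{Finite energy solutions of the Yang-Mills equations in $\R^{3+1}$}, Ann. of Math. \textbf{142} (1995).

\bibitem{MS} M. Machedon and J. Sterbenz, \emph{Almost optimal local well-posedness for the $(3+1)$-dimensional Maxwell-Klein-Gordon equations}, J. Amer. Math. Soc. \textbf{17} (2004).

\bibitem{MN} N. Masmoudi and K. Nakanishi, \emph{Uniqueness of finite energy solutions for Maxwell-Dirac and Maxwell-Klein-Gordon equations}, Comm. Math. Phys. \textbf{243} (2003).

\bibitem{MoS} S. Modena and L. Sz\'ekelyhidi, Jr., \emph{Non-uniqueness for the transport equation with Sobolev vector fields}, Ann. PDE \textbf{4} (2018).

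\bibitem{Nash} J. Nash, \emph{$C^1$ isometric imbeddings}, Ann. of Math. \textbf{60} (1954).

\bibitem{Oh} S.-J. Oh, \emph{Finite energy global well-posedness of the Yang-Mills equations on $\R^{1+3}$: an approach using the Yang-Mills heat flow}, Duke Math. J. \textbf{164} (2015).

\bibitem{Pecher} H. Pecher, \emph{Unconditional well-posedness below energy norm for the Maxwell-Klein-Gordon system}, arXiv:1710.11399.

\bibitem{ST1} S. Selberg and A. Tesfahun, \emph{Finite-energy global well-posedness of the Maxwell-Klein-Gordon system in Lorenz gauge}, Comm. Partial Differential Equations \textbf{35} (2010); arXiv:1001.5373.

\bibitem{ST2} S. Selberg and A. Tesfahun, \emph{Null structure and local well-posedness in the energy class for the Yang-Mills equations in Lorenz gauge}, J. Eur. Math. Soc. \textbf{18} (2016).

\bibitem{Tao} T. Tao, \emph{Local well-posedness of the Yang-Mills equation in the temporal gauge below the energy norm}, J. Differential Equations \textbf{189} (2003).

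\bibitem{Zhou} Y. Zhou, \emph{Uniqueness of generalized solutions to nonlinear wave equations}, Amer. J. Math. \textbf{122} (2000).

\end{thebibliography}

\end{document}
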